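\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Kl}{\operatorname{Kl}}
\allowdisplaybreaks

\title[Central values of prescribed size and argument]{Central values of Dirichlet $L$-functions of prescribed size and argument}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The central values of Dirichlet $L$-functions are expected to be dense in $\mathbb C$, and those attached to real characters to be dense in $[0,\infty)$. We prove both statements up to a bounded factor in the modulus. There is an absolute constant $C$ such that every interval $[x,Cx]$ with $x>0$ contains $L(\frac12,\chi)$ for infinitely many real primitive characters $\chi$. For complex characters the argument can also be prescribed, to any accuracy. For conductors of size $Q$ the results are uniform in the range $|\log x|\le c\sqrt{\log Q/\log\log Q}$, and for $\log x\ll\log\log Q$ we obtain as many characters, up to a constant factor, as the Keating--Snaith model predicts. All the results are unconditional.
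\end{abstract}

\maketitle

\section{Introduction}

A basic question about a family of $L$-functions is which numbers can be approximated by its central values. Ramachandra asked whether the values $\zeta(\frac12+it)$ are dense in $\mathbb C$, see \cite[Section 2]{S3}, and the same question can be put for the values $L(\frac12,\chi)$ of primitive Dirichlet characters. Kowalski and Nikeghbali \cite{KN} related such problems to the moment conjectures, and proved density for $L$-functions over $\mathbb F_p[t]$ with $p$ varying.

One difficulty is that central values of moderate size should be rare. Write $\log_2=\log\log$. Keating and Snaith \cite{KS} conjectured that for real characters of conductor about $Q$, the quantity $\log L(\frac12,\chi)$ is approximately normal with mean $\frac12\log_2Q$ and variance $\log_2Q$. For characters modulo a prime $Q$, the expected mean and variance of $\log|L(\frac12,\chi)|$ are $0$ and $\frac12\log_2Q$. So almost all central values should tend to $0$ or to $\infty$.

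Lower bounds towards conjectures of this kind were obtained by Bui, Evans, Lester and Pratt \cite{BELP1} and, under the Generalized Riemann Hypothesis (GRH), by Radziwi\l\l\ and Soundararajan \cite{RS}. They concern intervals for $\log|L|$ whose length has order $\sqrt{\log_2Q}$. Soundararajan's resonance method \cite{S2} produces very large central values, and Hough \cite{H} showed that their argument can be prescribed. Very small non-zero values were found by Caro, Pazuki and Pengo (see \cite[Section 1.2]{DWZZ}) and by Dong, Wang, Zhang and Zhao \cite{DWZZ}. None of these results places infinitely many central values in a compact subset of $\mathbb C\setminus\{0\}$, and to our knowledge it was an open problem whether the central values have any limit point other than $0$ and $\infty$. We show that they have limit points of every order of magnitude and in every direction.

\subsection{Main results}
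For odd squarefree $d>0$ let $\chi_{8d}=(\frac{8d}{\cdot})$. Define
\[
N_{\mathbb R}(X;V,C)=\#\big\{X\le d\le2X\text{ odd squarefree}:\ C^{-1}e^V\le L(\tfrac12,\chi_{8d})\le Ce^V\big\}.
\]

\begin{theorem}\label{thm1}
There are absolute constants $c>0$ and $C>1$ such that, as $X\to\infty$,
\[
N_{\mathbb R}(X;V,C)\ge X^{1-o(1)}
\]
uniformly for $|V|\le c\sqrt{\log X/\log_2X}$.
\end{theorem}

\begin{remark}
It is not known that $L(\frac12,\chi_{8d})\ge0$, so the sign is part of the conclusion. The unconditional result of Caro, Pazuki and Pengo concerns $|L(\frac12,\chi)|$. The positive values found in \cite[Theorem 1.1]{DWZZ} are smaller than ours, but they depend on GRH.
\end{remark}

For a prime $q$, let $N_{\mathbb C}(q;V,C,\varphi,\delta)$ be the number of even primitive characters $\chi$ modulo $q$ such that
\[
C^{-1}e^V\le|L(\tfrac12,\chi)|\le Ce^V\qquad\text{and}\qquad\big|\arg\big(e^{-i\varphi}L(\tfrac12,\chi)\big)\big|\le\delta.
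\]

\begin{theorem}\label{thm2}
There are absolute constants $c>0$ and $C>1$ such that for each fixed $\delta>0$, as $q\to\infty$ through the primes,
\[
N_{\mathbb C}(q;V,C,\varphi,\delta)\ge q^{1-o(1)}
\]
uniformly for $\varphi\in\mathbb R$ and $|V|\le c\sqrt{\log q/\log_2q}$.
\end{theorem}

The constant $C$ does not depend on $\delta$. Letting $\delta\to0$, we find that the set of limit points of the values $L(\frac12,\chi)$ meets every radial segment $\{re^{i\varphi}:x\le r\le C^2x\}$ with $x>0$. In particular this set is uncountable.

For smaller $V$ we have more precise lower bounds.

\begin{theorem}\label{thm3}
For each $K\ge1$ there is $C_K>1$ with the following properties. If $X$ is large in terms of $K$ and $|V|\le K\log_2X$, then
\begin{equation}\label{eq:countR}
N_{\mathbb R}(X;V,C_K)\gg_K\frac{X}{\sqrt{\log_2X}}\exp\Big(-\frac{(V-\frac12\log_2X)^2}{2\log_2X}\Big).
\end{equation}
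If the prime $q$ is large in terms of $K$ and $\delta$, and $|V|\le K\log_2q$, then for all $\varphi$
\begin{equation}\label{eq:countC}
N_{\mathbb C}(q;V,C_K,\varphi,\delta)\gg_{K,\delta}\frac{q}{\sqrt{\log_2q}}\exp\Big(-\frac{V^2}{\log_2q}\Big).
\end{equation}
\end{theorem}

\begin{remark}
These are the orders of magnitude given by the Gaussian densities in the Keating--Snaith conjectures. For fixed $V$ they are $X(\log X)^{-1/8}(\log_2X)^{-1/2}$ and $q(\log_2q)^{-1/2}$. When $V\sim\beta\log_2q$ with $0<\beta<1$, the bound \eqref{eq:countC} matches the upper bound of Arguin and Creighton \cite{AC} for the whole tail.
\end{remark}

\begin{remark}
Density would follow if $C$ could be taken arbitrarily close to $1$. We do not prove this. Our weight does not control the primes beyond a small power of the conductor, and these cause fluctuations of bounded size in $\log|L(\frac12,\chi)|$.
\end{remark}

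\subsection{Main propositions}\label{sec:props}
We treat the two families together and write $L_\chi=L(\frac12,\chi)$.

In the \emph{real case} let $Q=X$, and fix a smooth function $\Psi\ge0$, not identically zero and supported in $(1,2)$. Choose an odd squarefree $d$ with probability proportional to $\Psi(d/Q)$, and let $\chi=\chi_{8d}$. For odd primes $p\nmid d$ put $x_p=\chi(p)$. For $p\mid d$ let the $x_p$ be independent fair random signs, so that $x_p^2=1$ always. Set
\[
\sigma^2=1,\qquad\nu=\tfrac12,\qquad\mathcal J=\{0\},\qquad\varphi=0.
\]
In the \emph{complex case} let $Q=q$, choose $\chi$ uniformly among the even primitive characters modulo $q$, and put $x_p=\chi(p)$. Let $\varphi\in\mathbb R$ and set
\[
\sigma^2=\tfrac12,\qquad\nu=0,\qquad\mathcal J=\{-\tfrac12,\tfrac12\}.
\]
In both cases $\mathbb P$ and $\E$ denote probability and expectation, and $x_p=u_p+iv_p$ with $u_p,v_p$ real.

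Fix $K\ge1$. Let $N=Q^{1/200}$ and $y=N^\eta$, where $0<\eta<1$ is sufficiently small in terms of $K$. Let $\mathcal P_1$ be the set of primes in $((\log Q)^2,(\log Q)^3]$, and let $\mathcal P$ be the set of the remaining odd primes up to $y$. Then
\[
\Lambda:=\sum_{p\in\mathcal P}\frac1p=\log_2Q+O_\eta(1),\qquad\Lambda_1:=\sum_{p\in\mathcal P_1}\frac1p=\log\tfrac32+o(1).
\]
The weight depends on two real parameters $U$ and $\lambda$, subject to
\begin{equation}\label{eq:ranges}
|U|\le(K+1)\log_2Q,\qquad|\lambda|\le c_1\sqrt{\log Q/\log_2Q},
\end{equation}
where $c_1>0$ is a small absolute constant. Fix a real smooth function $w$ supported in $[-1,1]$ such that
\begin{equation}\label{eq:w}
w(0)=1,\qquad w(t)=\int_{\mathbb R}\widehat w(\xi)e^{-i\xi t}\,d\xi,\qquad\widehat w(\xi)\ll e^{-|\xi|^{1/2}}.
\end{equation}
Such functions exist by \cite{I}. With $n$ running over squarefree integers, define
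\begin{align*}
S(z,j)&=\sum_{p\mid n\Rightarrow p\in\mathcal P}w\Big(\frac{\log n}{\log N}\Big)\prod_{p\mid n}\frac{zu_p+ijv_p}{\sqrt p},\\
R&=\sum_{j\in\mathcal J}\frac{e^{-ij\varphi}}{2\pi i}\int_{(0)}\exp\Big(-z^4-zU+\frac{\sigma^2\Lambda}2(z^2-j^2)\Big)S(z,j)\,dz,\\
T&=\sum_{\substack{p\mid n\Rightarrow p\in\mathcal P_1\\\omega(n)\le k_0}}\prod_{p\mid n}\frac{\lambda u_p}{\sqrt p},\qquad k_0=\Big\lfloor\frac{\log N}{3\log_2Q}\Big\rfloor.
\end{align*}
Here $\omega(n)$ is the number of prime factors of $n$. Both sums over $n$ are supported on $n\le N$. The substitution $(z,j)\mapsto(\overline z,-j)$ shows that $R$ is real. Our weight is
\[
W=R^2T^2\ge0.
\]
Finally, put
\begin{equation}\label{eq:V}
V=U+\nu\log_2Q+2\sigma^2\lambda\Lambda_1
\end{equation}
and
\[
D(m)=\frac1{\sqrt\Lambda}\exp\Big(-\frac{(U-m\Lambda)^2}{2\sigma^2\Lambda}\Big),\qquad\mathcal M=D(0)\prod_{p\in\mathcal P_1}\Big(1+\frac{\sigma^2\lambda^2}p\Big).
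\]
By \eqref{eq:ranges}, each of $D(0)$, $\mathcal M$, $e^V\mathcal M$ and $e^{2V}\mathcal M$ is at least $Q^{-o(1)}$. Errors that save a power of $Q$ are therefore negligible.

The theorems follow from three propositions. In each of them $Q$ is large in terms of $K$, and the estimates are uniform in $U$, $\lambda$ and $\varphi$.

\begin{proposition}\label{prop1}
We have
\[
\re\big(e^{-i\varphi}\,\E[L_\chi W]\big)\gg_Ke^V\mathcal M.
\]
\end{proposition}

\begin{proposition}\label{prop2}
We have
\[
\E[W]\ll_K\mathcal M,\qquad\E\big[|L_\chi|^2W\big]\ll_Ke^{2V}\mathcal M,\qquad\E[W^2]\ll_KD(0)e^{O(\lambda^2)}.
\]
\end{proposition}

In the complex case let $\epsilon_\chi=q^{-1/2}\sum_{a\bmod q}\chi(a)e^{2\pi ia/q}$. Then $|\epsilon_\chi|=1$, and the functional equation gives
\begin{equation}\label{eq:fe}
L_\chi=\epsilon_\chi\overline{L_\chi}.
\end{equation}

\begin{proposition}\label{prop3}
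In the complex case, for a fixed integer $h$, each of
\[
\E[\epsilon_\chi^hW]\ \ (h\ne0),\qquad\E[\epsilon_\chi^hL_\chi W]\ \ (h\ne0,-1),\qquad\E\big[\epsilon_\chi^h|L_\chi|^2W\big]\ \ (|h|\ge2)
\]
is $O_h(q^{-1/20})$.
\end{proposition}

\subsection{Discussion of the proofs and plan of the paper}
Let $Y=\sum_{p\in\mathcal P}x_p/\sqrt p$. The polynomial $R$ imitates
\[
\Phi(\re Y-U)\sum_{j\in\mathcal J}e^{ij(\im Y-\varphi)},\qquad\Phi(t)=\frac1{2\pi}\int_{\mathbb R}e^{-\tau^4+i\tau t}\,d\tau.
\]
Thus $R^2$ confines the modulus of the Euler product over $\mathcal P$ to a bounded multiplicative window. In the complex case it also contains the factor $2+2\cos(\im Y-\varphi)$, which favours the argument $\varphi$. The polynomial $T$ is a resonator in the sense of \cite{S2}. It moves $\log|L_\chi|$ a long way, and since $\Lambda_1\ll1$ it adds only a bounded amount of variance. A resonator alone would leave a variance of order $\log_2Q$ from the other primes, and the role of $R$ is to remove this.

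Against the weight $W$, the second moment of $L_\chi$ is comparable with the square of the first. This determines the size of $L_\chi$ on a set of positive weight. As $W\ge0$, the first moment also determines the sign. In the complex case the root number fixes the argument modulo $\pi$, and the first moment selects the correct one of the two directions.

Several of the devices come from earlier work. The detection of signs by non-negative weights goes back to Selberg's work on critical zeros. It is applied to central values in \cite{BELP2}, with weights that imitate Euler products and with main terms evaluated prime by prime as in \cite{BELP1}. First and second moments are compared against a resonator by Caro, Pazuki and Pengo and in \cite{DWZZ}. Root numbers are used to restrict the argument in \cite{H,BV,E}. Dirichlet polynomials that localize a sum over primes appear in \cite{ABR,AB}. Our version combines the saddle point method of \cite{Se} with the smooth truncation of \cite[Appendix D]{GT}.

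Section \ref{sec:real} deduces the results for real characters from the propositions, and Section \ref{sec:complex} does the same for complex characters. The propositions are proved in Section \ref{sec:proofs}.

\section{Proof of Theorem \ref{thm1} and the first part of Theorem \ref{thm3}}\label{sec:real}

We use the following form of the Paley--Zygmund inequality.

\begin{lemma}\label{lem:PZ}
Let $Z$ be a complex random variable, let $W'\ge0$, and let $a,A,M>0$. Suppose that
\[
\E[W'\re Z]\ge aM,\qquad\E[W']\le AM,\qquad\E\big[W'|Z|^2\big]\le AM.
\]
Put $C=4A/a$ and $\mathcal A=\{\re Z\ge C^{-1},\ |Z|\le C\}$. Then $\E[W'\mathbf 1_{\mathcal A}]\ge aM/(2C)$.
\end{lemma}

\begin{proof}
Pointwise we have $\re Z\le C^{-1}+C^{-1}|Z|^2+C\mathbf 1_{\mathcal A}$. Multiplying by $W'$ and averaging gives $aM\le aM/2+C\,\E[W'\mathbf 1_{\mathcal A}]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1} and \eqref{eq:countR} assuming Propositions \ref{prop1} and \ref{prop2}]
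Apply Lemma \ref{lem:PZ} with $Z=e^{-V}L_\chi$, $W'=W$ and $M=\mathcal M$. The constants $a$, $A$ and $C$ depend only on $K$. As $L_\chi$ is real, $\mathcal A$ is the event $C^{-1}e^V\le L_\chi\le Ce^V$. By the Cauchy--Schwarz inequality and the bound $\mathcal M\ge D(0)$,
\begin{equation}\label{eq:CS}
\mathbb P(\mathcal A)\ge\frac{\E[W\mathbf 1_{\mathcal A}]^2}{\E[W^2]}\gg_KD(0)e^{-O(\lambda^2)}.
\end{equation}
Each $d$ has probability $O(1/Q)$, so $N_{\mathbb R}(Q;V,C)\gg Q\,\mathbb P(\mathcal A)$. It remains to solve \eqref{eq:V} for a given $V$.

For \eqref{eq:countR} take $\lambda=0$ and $U=V-\nu\log_2Q$. Since $\Lambda=\log_2Q+O_K(1)$, we have
\[
D(0)\asymp_K\frac1{\sqrt{\log_2Q}}\exp\Big(-\frac{U^2}{2\sigma^2\log_2Q}\Big),
\]
and \eqref{eq:countR} follows.

For Theorem \ref{thm1} take $K=1$, $U=0$ and $\lambda=(V-\nu\log_2Q)/(2\sigma^2\Lambda_1)$. With $c=c_1/4$, this satisfies \eqref{eq:ranges} for large $Q$. The right side of \eqref{eq:CS} is then at least $\exp(-O(\log Q/\log_2Q))$.
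\end{proof}

\section{Proof of Theorem \ref{thm2} and the second part of Theorem \ref{thm3}}\label{sec:complex}

\begin{proof}[Proof of Theorem \ref{thm2} and \eqref{eq:countC} assuming Propositions \ref{prop1}, \ref{prop2} and \ref{prop3}]
We may assume that $\delta<1$. Write $e^{-2i\varphi}\epsilon_\chi=e^{i\theta}$ with $|\theta|\le\pi$. For a fixed integer $H\ge2$ let $W'=WF_H$, where
\[
F_H=\sum_{|h|<H}\Big(1-\frac{|h|}H\Big)e^{ih\theta}=\frac1H\Big(\frac{\sin(H\theta/2)}{\sin(\theta/2)}\Big)^2.
\]
Expand $F_H$ and apply Proposition \ref{prop3}. By \eqref{eq:fe} we have $e^{-i\theta}e^{-i\varphi}L_\chi=\overline{e^{-i\varphi}L_\chi}$, which deals with the term $h=-1$ in the first moment. In the second moment we bound the terms $h=\pm1$ using $W\ge0$. This gives
\begin{align*}
\E[W']&=\E[W]+O_H(q^{-1/20}),\\
\re\big(e^{-i\varphi}\E[L_\chi W']\big)&=(2-1/H)\re\big(e^{-i\varphi}\E[L_\chi W]\big)+O_H(q^{-1/20}),\\
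\E\big[|L_\chi|^2W'\big]&\le3\,\E\big[|L_\chi|^2W\big]+O_H(q^{-1/20}).
\end{align*}
So for $q$ large in terms of $K$ and $H$, Lemma \ref{lem:PZ} applies to $Z=e^{-V-i\varphi}L_\chi$ with $M=\mathcal M$. The constants $a$, $A$ and $C$ depend on $K$ but not on $H$, and $\E[W'\mathbf 1_{\mathcal A}]\ge a\mathcal M/(2C)$.

Where $|\theta|>2\delta$ we have $F_H\le1/(H\sin^2\delta)$. This event therefore contributes $O_K(\mathcal M/(H\delta^2))$ to $\E[W']$. Choose $H$ in terms of $K$ and $\delta$ so that the contribution is at most $a\mathcal M/(4C)$, and let $\mathcal B=\mathcal A\cap\{|\theta|\le2\delta\}$. Since $F_H\le H$, we obtain $\E[W\mathbf 1_{\mathcal B}]\gg_{K,\delta}\mathcal M$. As in \eqref{eq:CS},
\[
\mathbb P(\mathcal B)\gg_{K,\delta}D(0)e^{-O(\lambda^2)}.
\]

By \eqref{eq:fe} we have $Z^2=e^{i\theta}|Z|^2$. On $\mathcal B$ we also have $\re Z>0$, so $\arg Z=\theta/2\in[-\delta,\delta]$. Moreover $C^{-1}\le|Z|\le C$ there. Hence $N_{\mathbb C}(q;V,C,\varphi,\delta)\gg q\,\mathbb P(\mathcal B)$. The two choices of $U$ and $\lambda$ made in Section \ref{sec:real} now give \eqref{eq:countC} and Theorem \ref{thm2}.
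\end{proof}

\section{Proofs of Propositions \ref{prop1}, \ref{prop2} and \ref{prop3}}\label{sec:proofs}

We first quote the twisted moments that we need. Put $\rho=c_0/\log Q$, where $c_0>0$ is a small absolute constant.

For $k\in\{1,2\}$ and $\alpha=(\alpha_1,\dots,\alpha_k)$, let
\[
A_\alpha(\ell)=\sum_{\substack{n_1,\dots,n_k\text{ odd}\\n_1\cdots n_k\ell=\square}}\ \prod_{i=1}^kn_i^{-1/2-\alpha_i}\prod_{p\mid n_1\cdots n_k\ell}\frac p{p+1},
\]
continued meromorphically from $\re\alpha_i>0$. For $e\in\{\pm1\}^k$ write $e\alpha=(e_i\alpha_i)_i$ and
\[
g_e(\alpha)=\frac1{\int\Psi}\int\Psi(t)\prod_{i:\,e_i=-1}\Big(\frac{8Qt}\pi\Big)^{-\alpha_i}\frac{\Gamma(\frac14-\frac{\alpha_i}2)}{\Gamma(\frac14+\frac{\alpha_i}2)}\,dt.
\]

\begin{lemma}\label{lem:realmom}
In the real case, let $\ell\le Q$ be odd and squarefree. Then $\E[\chi(\ell)]=\mathbf 1_{\ell=1}+O(\ell^{1/2}Q^{-1/4})$. For $k\in\{1,2\}$, $|\alpha_1|=\rho$ and, if $k=2$, $|\alpha_2|=2\rho$, we have
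\[
\E\Big[\chi(\ell)\prod_{i=1}^kL(\tfrac12+\alpha_i,\chi)\Big]=\sum_{e\in\{\pm1\}^k}g_e(\alpha)A_{e\alpha}(\ell)+O(\ell^{1/2}Q^{-1/4}).
\]
\end{lemma}

The first assertion is a standard consequence of the P\'olya--Vinogradov inequality. The second is the shifted form of Soundararajan's twisted moments \cite{S1}. It is proved, with a stronger error term, by Young \cite{Y} for $k=1$ and by Sono \cite{So} for $k=2$.

\begin{lemma}\label{lem:complexmom}
In the complex case, let $(a,b)=1$ and $4ab\le q$, and write $\chi(a/b)=\chi(a)\overline{\chi(b)}$. Up to errors $O((ab)^{1/2}q^{-1/4})$, we have
\[
\E[\chi(a/b)]=\mathbf 1_{ab=1},\qquad\E[L_\chi\chi(a/b)]=\frac{\mathbf 1_{a=1}}{\sqrt b},\qquad\E\big[|L_\chi|^2\chi(a/b)\big]=\frac{\log(c_2q/ab)}{\sqrt{ab}},
\]
where $c_2>0$ is an absolute constant.
\end{lemma}

The first formula is orthogonality. For the other two see \cite[Lemma 4.1]{DWZZ}, where the last is taken from \cite{B}.

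\subsection{The main terms as product functionals}\label{sec:model}
In the complex case $R$ and $T$ are linear combinations of the monomials $\chi(a/b)$ with $(a,b)=1$, and we call $ab$ the height of such a monomial. In the real case they are combinations of the monomials $\prod_{p\mid\ell}x_p$ with $\ell$ odd and squarefree, which have height $\ell$. Averaging over the auxiliary signs turns $\prod_{p\mid\ell}x_p$ into $\chi(\ell)$.

Let $\|\cdot\|$ be the sum of the absolute values of the coefficients. Both the height and this norm are submultiplicative. The monomials in $R$ and $T$ have height at most $N$. We have $\|T\|\le N$, because $|\lambda|\le\sqrt p$ on $\mathcal P_1$. Also, $(1+|\tau|)^{\omega(n)}\le\omega(n)!\,e^{1+|\tau|}\le ne^{1+|\tau|}$, so
\[
\|R\|\ll\sum_{n\le N}n^{-1/2}\int_{\mathbb R}e^{-\tau^4}(1+|\tau|)^{\omega(n)}\,d\tau\ll N^{3/2}.
\]
Hence
\begin{equation}\label{eq:norm}
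\|W\|\ll N^5,\qquad\|W^2\|\ll N^{10},
\end{equation}
and all heights in $W$ and $W^2$ are at most $N^8$. When Lemmas \ref{lem:realmom} and \ref{lem:complexmom} are applied to $W$ or $W^2$, the total error is $O(N^{14}Q^{-1/4})=O(Q^{-1/20})$.

We express the main terms through linear functionals $\mu=\bigotimes_p\mu_p$ with $\mu_p(1)=1$. Here $\mu_p$ acts on Laurent polynomials in $x_p$, subject to $x_p^2=1$ in the real case. Let $\mu^{(0)}$ be the functional that extracts the constant term. Then in both cases
\begin{equation}\label{eq:mom0}
\E[W^r]=\mu^{(0)}(W^r)+O(Q^{-1/20})\qquad(r=1,2).
\end{equation}

In the real case put $t_i=p^{-1/2-\alpha_i}$ and
\[
E_p^\pm=\frac12\Big(\prod_{i=1}^k(1-t_i)^{-1}\pm\prod_{i=1}^k(1+t_i)^{-1}\Big).
\]
The Euler factor of $A_\alpha(\ell)$ at an odd prime $p$ is $(1+pE_p^+)/(p+1)$ if $p\nmid\ell$, and $pE_p^-/(p+1)$ if $p\mid\ell$. In particular $A_\alpha(1)$ is $\prod_{i\le l}\zeta(1+\alpha_i+\alpha_l)$ times a function that is holomorphic near $\alpha=0$ and positive at $\alpha=0$. Define $\mu_\alpha^{(k)}$ by
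\[
\mu_{\alpha,p}^{(k)}(x_p)=\frac{pE_p^-}{1+pE_p^+}.
\]
Lemma \ref{lem:realmom} and Cauchy's formula on the circles of that lemma give
\begin{equation}\label{eq:momR}
\E[L_\chi^kW]=\frac1{(2\pi i)^k}\oint\sum_eg_e(\alpha)A_{e\alpha}(1)\mu_{e\alpha}^{(k)}(W)\prod_{i=1}^k\frac{d\alpha_i}{\alpha_i}+O(Q^{-1/20}).
\end{equation}

In the complex case define, for $h\ge1$,
\[
\mu_p^{(1)}(x_p^h)=0,\qquad\mu_p^{(1)}(x_p^{-h})=p^{-h/2},\qquad\mu_{\alpha,p}^{(2)}(x_p^{\pm h})=p^{-h(1/2+\alpha)}.
\]
Lemma \ref{lem:complexmom} gives
\begin{align}
\E[L_\chi W]&=\mu^{(1)}(W)+O(Q^{-1/20}),\label{eq:momC1}\\
\E\big[|L_\chi|^2W\big]&=\frac1{2\pi i}\oint_{|\alpha|=\rho}(c_2q)^\alpha\mu_\alpha^{(2)}(W)\frac{d\alpha}{\alpha^2}+O(Q^{-1/20}).\label{eq:momC2}
\end{align}

From now on $\mu$ denotes any one of these functionals, with shifts of modulus at most $2\rho$. We call its superscript $k\in\{0,1,2\}$ its \emph{order}. Put $m=k\sigma^2$. Put $m'=-\frac12$ for the functional of order $1$ in the complex case, and $m'=0$ otherwise. For odd $p\le y$ the definitions give
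\begin{equation}\label{eq:loc1}
\mu_p(u_p)=\frac1{\sqrt p}\Big(m+O\Big(\frac1p+\frac{\log p}{\log Q}\Big)\Big),\qquad\mu_p(iv_p)=\frac{m'}{\sqrt p},
\end{equation}
and, for $z,z'\in\mathbb C$ and $j,j'\in\mathcal J\cup\{0\}$,
\begin{equation}\label{eq:loc2}
\mu_p\big((zu_p+ijv_p)(z'u_p+ij'v_p)\big)=\sigma^2(zz'-jj')+O\Big(\frac{(1+|z|)(1+|z'|)}p\Big).
\end{equation}
Also, $\mu_p$ is $O(1)$ on monomials of degree at most $4$ in $u_p,v_p$. These implied constants are absolute. Since $\mathcal P$ and $\mathcal P_1$ are disjoint,
\[
\mu(W^r)=\mu(R^{2r})\,\mu(T^{2r}).
\]

\subsection{Preparatory lemmas}
We begin with the resonator.

\begin{lemma}\label{lem:T}
If $c_1$ is small enough then, uniformly in $\lambda$ and the shifts,
\[
\mu(T^2)=(1+o(1))\,e^{2m\lambda\Lambda_1}\prod_{p\in\mathcal P_1}\Big(1+\frac{\sigma^2\lambda^2}p\Big)\qquad\text{and}\qquad\mu(T^4)\ll e^{O(\lambda^2)}.
\]
\end{lemma}

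\begin{proof}
For $r\in\{2,4\}$, the bounds $\mu_p(u_p)\ll p^{-1/2}$ and $|\lambda|\le\sqrt p$ give
\[
\prod_{p\in\mathcal P_1}\sum_{i=0}^r\binom ri\Big(\frac{2|\lambda|}{\sqrt p}\Big)^i|\mu_p(u_p^i)|\le e^{O(1+\lambda^2)}.
\]
The case $r=4$ proves the second claim. By the case $r=2$ and Rankin's trick, removing the conditions $\omega(n)\le k_0$ changes $\mu(T^2)$ by at most $2^{-k_0}e^{O(1+\lambda^2)}$. We have $k_0\gg\log Q/\log_2Q$, and the claimed main term is at least $e^{-O(|\lambda|)}$. So the change is negligible when $c_1$ is small.

The unrestricted sum is a product over $p\in\mathcal P_1$. By \eqref{eq:loc1} and \eqref{eq:loc2} its factors are
\[
\mu_p\Big(\Big(1+\frac{\lambda u_p}{\sqrt p}\Big)^2\Big)=\Big(1+\frac{\sigma^2\lambda^2}p\Big)\exp\Big(\frac{2m\lambda}p+O\Big(\frac{(1+|\lambda|)^3}{p^2}+\frac{|\lambda|\log p}{p\log Q}\Big)\Big).
\]
The error terms sum to $o(1)$, as $|\lambda|\le\sqrt{\log Q}$ and $(\log Q)^2<p\le(\log Q)^3$.
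\end{proof}

We turn to $R$. Until the end of the proof of Lemma \ref{lem:Rlower}, implied constants do not depend on $\eta$, and $Q$ is large in terms of $K$ and $\eta$. By \eqref{eq:w},
\[
R=\sum_{j\in\mathcal J}\frac{e^{-ij\varphi}}{2\pi i}\int\!\!\int e^{-z^4-zU}\,\widehat w(\xi)\prod_{p\in\mathcal P}G_p(z,j,\xi)\,d\xi\,dz,
\]
where
\[
G_p(z,j,\xi)=\exp\Big(\frac{\sigma^2(z^2-j^2)}{2p}\Big)\Big(1+\frac{zu_p+ijv_p}{p^{1/2+i\xi/\log N}}\Big).
\]
The integrand is entire in $z$ and decays rapidly in vertical strips, so $z$ may run over any vertical line.

Let $r\in\{2,4\}$. For $\mathbf z\in\mathbb C^r$, $\mathbf j\in\mathcal J^r$ and $\boldsymbol\xi\in\mathbb R^r$, write
\[
Z=\sum_lz_l,\qquad J=\sum_lj_l,\qquad B=2+\sum_l|z_l|,\qquad\Xi=1+\sum_l|\xi_l|,
\]
and put $\mathfrak q=\frac12\sigma^2(Z^2-J^2)+mZ+m'J$. Define
\[
f_p=e^{-\mathfrak q/p}\,\mu_p\Big(\prod_{l=1}^rG_p(z_l,j_l,\xi_l)\Big),\qquad\Pi=\prod_{p\in\mathcal P}f_p,\qquad\delta_p=\min\Big(1,\frac{\Xi\log p}{\log N}\Big).
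\]
Mertens' estimates, with a split at $p=N^{1/\Xi}$ for the second bound, give
\begin{equation}\label{eq:delta}
\sum_{p\le y}\frac{\delta_p}p\ll\min\big(\eta\Xi,\ \log(2\Xi)\big).
\end{equation}

\begin{lemma}\label{lem:Pi}
There is an absolute constant $C_0$ such that for $p\in\mathcal P$ with $p\ge C_0B^2$,
\begin{equation}\label{eq:fp}
f_p=\exp\Big(O\Big(\frac{B^2\delta_p}p+\frac{B^3}{p^{3/2}}\Big)\Big).
\end{equation}
Moreover $|\Pi|\le\exp\big(O(B^3+\log^3(2\Xi))\big)$.
\end{lemma}

\begin{proof}
Let $p\ge C_0B^2$ and multiply out the $r$ linear factors. We have $p^{-i\xi_l/\log N}=1+O(\delta_p)$ and $\log p/\log Q\le\delta_p$. The terms of degree at least $3$ contribute $O(B^3p^{-3/2})$. By \eqref{eq:loc1} and \eqref{eq:loc2}, the value of $\mu_p$ on the product of the linear factors is
\[
1+\frac1p\Big(mZ+m'J+\sigma^2\sum_{i<l}(z_iz_l-j_ij_l)\Big)+O\Big(\frac{B^2\delta_p}p+\frac{B^3}{p^{3/2}}\Big).
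\]
If $C_0$ is large we may take the logarithm, at the cost of an error $O(B^4/p^2)=O(B^3p^{-3/2})$. The exponential factors in the $G_p$ add $\sigma^2\sum_l(z_l^2-j_l^2)/(2p)$, which brings the main term to $\mathfrak q/p$. This proves \eqref{eq:fp}.

For $p<C_0B^2$ we have trivially $|f_p|\le\exp(O(B^2/p))\le\exp(O(B^3p^{-3/2}))$. With \eqref{eq:delta} we get $|\Pi|\le\exp(O(B^3+B^2\log(2\Xi)))$. Finally $B^2\log(2\Xi)\le B^3+\log^3(2\Xi)$.
\end{proof}

Let $\kappa=(U/\Lambda-m)/\sigma^2$, so that $\kappa\ll_K1$. In the expansion of $\mu(R^r)$ we take $z_l=\kappa/r+i\tau_l$ for each $l$. With $t=\tau_1+\dots+\tau_r$, completing the square gives
\[
\mathfrak q\Lambda-ZU=-\frac{(U-m\Lambda)^2}{2\sigma^2\Lambda}-\frac{\sigma^2\Lambda t^2}2+\Big(m'J-\frac{\sigma^2J^2}2\Big)\Lambda.
\]
We arrive at the exact formula
\begin{equation}\label{eq:exact}
\mu(R^r)=D(m)\sum_{\mathbf j\in\mathcal J^r}e^{-iJ\varphi}\,e^{(m'J-\sigma^2J^2/2)\Lambda}\,I_{\mathbf j},
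\end{equation}
where
\[
I_{\mathbf j}=\frac{\sqrt\Lambda}{(2\pi)^r}\int_{\mathbb R^{2r}}e^{-\sigma^2\Lambda t^2/2}\;\Pi\,\prod_{l=1}^re^{-z_l^4}\,\widehat w(\xi_l)\,d\tau_l\,d\xi_l.
\]

\begin{lemma}\label{lem:Rupper}
We have $I_{\mathbf j}\ll_K1$. In particular, if $m'=0$ then $\mu(R^r)\ll_KD(m)$ for $r\in\{2,4\}$.
\end{lemma}

\begin{proof}
Whenever $\re z_l\ll_K1$ for all $l$, Lemma \ref{lem:Pi} and \eqref{eq:w} give
\begin{equation}\label{eq:dom}
\Pi\prod_{l=1}^re^{-z_l^4}\,\widehat w(\xi_l)\ll_K\prod_{l=1}^re^{-\tau_l^2-|\xi_l|^{1/3}}.
\end{equation}
Discard the factor $e^{-\tau_r^2}$ and use $t$ as a variable in place of $\tau_r$. The integral over $t$ is $O(\Lambda^{-1/2})$, and the remaining integrals are bounded.
\end{proof}

For the functionals of order $1$ we need an asymptotic formula. Let $\mathbf j^*=(0,0)$ in the real case and $\mathbf j^*=(-\frac12,-\frac12)$ in the complex case.

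\begin{lemma}\label{lem:Rlower}
Let $\mu$ have order $1$ and let $r=2$. There is a positive number $\gamma\asymp_K1$, independent of the shift, with the following property. For each $\varepsilon>0$, if $\eta$ is small in terms of $K$ and $\varepsilon$, and $Q$ is large enough, then $|I_{\mathbf j^*}-\gamma|\le\varepsilon$.
\end{lemma}

\begin{proof}
Let $f_p^0$ and $\Pi^0(z_1,z_2)$ be the values of $f_p$ and $\Pi$ at $\boldsymbol\xi=0$ and, in the real case, at shift $\alpha=0$. The bound \eqref{eq:dom} also holds with $\Pi^0$ in place of $\Pi$. We first replace $\Pi$ by $\Pi^0$ in $I_{\mathbf j^*}$.

By \eqref{eq:dom} there is $B_0=B_0(K,\varepsilon)$ such that the region where some $|\tau_l|$ or $|\xi_l|$ exceeds $B_0$ contributes at most $\varepsilon/8$, with either $\Pi$ or $\Pi^0$. Consider the complementary region. Setting the shift to zero changes $\mu_p(u_p)$ by $O(p^{-1/2}\log p/\log Q)$, and setting $\xi_l=0$ changes $p^{-i\xi_l/\log N}$ by $O(\delta_p)$. Multiplying out the two linear factors, and using \eqref{eq:fp}, we find that
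\[
f_p-f_p^0\ll_{K,B_0}\frac{\delta_p}p,\qquad f_p^0=1+O_{K,B_0}(p^{-3/2}).
\]
Now \eqref{eq:delta} gives $\Pi-\Pi^0\ll_{K,B_0}\eta$. So for small $\eta$ the replacement changes $I_{\mathbf j^*}$ by at most $\varepsilon/2$. After it, each integral over $\xi_l$ equals $w(0)=1$.

Put $P(z_1,z_2)=e^{-z_1^4-z_2^4}\,\Pi^0(z_1,z_2)$. This function is entire, so Lemma \ref{lem:Pi} and Cauchy's estimate give $\partial P/\partial z_2\ll_Ke^{-\tau_1^2}$ on our lines. As $z_2=\overline{z_1}+it$, it follows that
\[
P(z_1,z_2)=P(z_1,\overline{z_1})+O_K\big(|t|e^{-\tau_1^2}\big).
\]
Integrating over $t$, we obtain $|I_{\mathbf j^*}-\gamma|\le\varepsilon/2+O_K(\Lambda^{-1/2})$, where
\[
\gamma=\frac1{(2\pi)^{3/2}\sigma}\int_{\mathbb R}\big|e^{-z^4}\big|^2\,\Pi^0(z,\overline z)\,d\tau,\qquad z=\frac\kappa2+i\tau.
\]

The bound $\gamma\ll_K1$ follows from Lemma \ref{lem:Pi}. For the lower bound, note that at $(z,\overline z)$ the exponential factors in $f_p^0$ have a positive product. In the real case the remaining factor is
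\[
1+\frac{2b_p\re z}{\sqrt p}+\frac{|z|^2}p\ge1-b_p^2\ge1-\frac1p,\qquad\text{where }b_p=\frac{\sqrt p}{p+1-1/p}.
\]
In the complex case $zu_p-\frac i2v_p=\frac12\big((z-\frac12)x_p+(z+\frac12)x_p^{-1}\big)$, and the remaining factor is
\[
1+\frac{|z+1|^2-\frac14}{2p}+\frac{|z+\frac12|^2}{4p^2}\ge1-\frac1{8p}.
\]
Hence $\Pi^0(z,\overline z)>0$ for all $\tau$. For $|\tau|\le1$ we have both $f_p^0\gg_K1$ and $f_p^0=1+O_K(p^{-3/2})$, so $\Pi^0(z,\overline z)\gg_K1$. Therefore $\gamma\gg_K1$.
\end{proof}

The last lemma concerns root numbers. Estimates of this type are used in \cite{H,BV,E}, and we include a proof of the form we need.

\begin{lemma}\label{lem:root}
In the complex case, fix an integer $h$. Uniformly for $(a,q)=1$, each of
\begin{gather*}
\E[\epsilon_\chi^h\chi(a)]\ \ (h\ne0),\qquad\E[\epsilon_\chi^hL_\chi\chi(a)]\ \ (h\ne0,-1),\\
\E\big[\epsilon_\chi^h|L_\chi|^2\chi(a)\big]\ \ (|h|\ge2)
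\end{gather*}
is $O_h(q^{-1/9})$.
\end{lemma}

\begin{proof}
For $h\ge1$ let
\[
\Kl_h(a)=q^{-(h-1)/2}\sum_{n_1\cdots n_h\equiv a\ (q)}e^{2\pi i(n_1+\dots+n_h)/q}.
\]
Deligne's bound states that $|\Kl_h(a)|\le h$. By orthogonality,
\begin{equation}\label{eq:Kl}
\E[\epsilon_\chi^h\chi(a)]=q^{-1/2}\big(\Kl_h(\overline a)+\Kl_h(-\overline a)\big)+O_h(q^{-3/2}),
\end{equation}
where $\overline a$ is the inverse of $a$ modulo $q$. Together with complex conjugation, this bounds the first quantity by $O_h(q^{-1/2})$.

For $k\in\{1,2\}$ the approximate functional equation \cite[Theorem 5.3]{IK} reads
\[
L_\chi^k=\sum_{n\ge1}\frac{d_k(n)}{\sqrt n}\big(\chi(n)+\epsilon_\chi^k\overline{\chi(n)}\big)\mathcal V_k\Big(\frac n{q^{k/2}}\Big).
\]
Here $d_k$ is the $k$-fold divisor function, and $t^l\mathcal V_k^{(l)}(t)\ll_{l,A}(1+t)^{-A}$. The case $k=1$ bounds the second quantity by $O_h(q^{-1/4})$.

For the third quantity we may assume by conjugation that $h\ge2$. By \eqref{eq:fe} we have $\epsilon_\chi^h|L_\chi|^2=\epsilon_\chi^{h-1}L_\chi^2$. Using the case $k=2$ and \eqref{eq:Kl}, we are reduced to the sums
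\[
q^{-1/2}\sum_{(n,q)=1}\frac{d_2(n)}{\sqrt n}\mathcal K(n)\mathcal V_2\Big(\frac nq\Big),\qquad\mathcal K(n)=\Kl_{h-1}(\pm\overline{an})\ \text{ or }\ \Kl_{h+1}(\pm\overline an).
\]
Each $\mathcal K$ is the trace function of a geometrically irreducible and geometrically non-trivial sheaf of weight $0$, with conductor bounded in terms of $h$. For such a function, for $M\ge1$, and for smooth $g$ supported in $[\frac12,2]$ with bounded derivatives, \cite[Theorem 1.15]{FKM} gives
\[
\sum_nd_2(n)\mathcal K(n)g(n/M)\ll_{h,\varepsilon}M(1+q/M)^{1/2}q^{-1/8+\varepsilon}.
\]
The terms with $n>q^{1+\varepsilon}$ or $q\mid n$ are negligible. A smooth dyadic partition then bounds our sums by $O_{h,\varepsilon}(q^{-1/8+2\varepsilon})$.
\end{proof}

\subsection{Proof of the propositions}
A functional of order $k$ has $m=k\sigma^2$, and
\[
D(k\sigma^2)=D(0)\exp\big(kU-\tfrac12k^2\sigma^2\Lambda\big).
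\]
Let $\mathcal M_k$ be the product of $D(k\sigma^2)$ and the main term in Lemma \ref{lem:T}. Then $\mathcal M_0=\mathcal M$, and by \eqref{eq:V},
\begin{equation}\label{eq:Mk}
\mathcal M_k\asymp_\eta e^{kV}\mathcal M\,(\log Q)^{-k\nu-k^2\sigma^2/2}.
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop1}]
Consider first the real case. By \eqref{eq:exact} and Lemmas \ref{lem:T} and \ref{lem:Rlower}, on the circle $|\alpha|=\rho$ we have
\[
\mu_{\pm\alpha}^{(1)}(W)=(\gamma+O(\varepsilon))\mathcal M_1.
\]
On this circle $A_{\pm\alpha}(1)=\pm a_0/\alpha+O(1)$, with an absolute constant $a_0>0$. Also $g_1(\alpha)=1$ and $g_{-1}(\alpha)=Q^{-\alpha}(1+O(\rho))$. Since
\[
\frac1{2\pi i}\oint\frac{1-Q^{-\alpha}}{\alpha^2}\,d\alpha=\log Q,
\]
formula \eqref{eq:momR} gives, for large $Q$,
\[
\E[L_\chi W]=(a_0\gamma+O(\varepsilon))\mathcal M_1\log Q,
\]
with an absolute implied constant. Recall that $\gamma\gg_K1$ independently of $\eta$. We choose $\varepsilon$ small in terms of $K$, and then fix $\eta$ as Lemma \ref{lem:Rlower} requires. Here $\nu+\sigma^2/2=1$, so the claim follows from \eqref{eq:Mk}.

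In the complex case the exponent in \eqref{eq:exact} is
\[
m'J-\frac{\sigma^2J^2}2=\frac14-\frac{(J+1)^2}4.
\]
This equals $\frac14$ for $\mathbf j=\mathbf j^*$ and is at most $0$ for the other $\mathbf j$. By \eqref{eq:momC1} and Lemmas \ref{lem:T}, \ref{lem:Rupper} and \ref{lem:Rlower},
\[
e^{-i\varphi}\,\E[L_\chi W]=\big(\gamma+O(\varepsilon)+O_K(e^{-\Lambda/4})\big)e^{\Lambda/4}\mathcal M_1.
\]
We choose $\varepsilon$ and $\eta$ as before. Now $\nu+\sigma^2/2=\frac14$, so \eqref{eq:Mk} gives $e^{\Lambda/4}\mathcal M_1\asymp_Ke^V\mathcal M$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop2}]
The parameter $\eta$ is now fixed in terms of $K$. Functionals of order $0$ or $2$ have $m'=0$. So Lemmas \ref{lem:T} and \ref{lem:Rupper} give $\mu(W)\ll_K\mathcal M_k$ for $k\in\{0,2\}$, and also $\mu^{(0)}(W^2)\ll_KD(0)e^{O(\lambda^2)}$. With \eqref{eq:mom0}, this proves the first and third bounds.

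In the real case, on the circles in \eqref{eq:momR} with $k=2$, each of $|\alpha_1|$, $|\alpha_2|$ and $|\alpha_1\pm\alpha_2|$ is at least $\rho$. Hence $g_e(\alpha)A_{e\alpha}(1)\ll(\log Q)^3$, and
\[
\E[L_\chi^2W]\ll_K\mathcal M_2(\log Q)^3.
\]
In the complex case \eqref{eq:momC2} gives $\E[|L_\chi|^2W]\ll_K\mathcal M_2\log Q$. The exponent $2\nu+2\sigma^2$ equals $3$ in the real case and $1$ in the complex case. The second bound therefore follows from \eqref{eq:Mk}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop3}]
Apply Lemma \ref{lem:root} to each monomial of $W$. By \eqref{eq:norm} the total is $O_h(N^5q^{-1/9})=O_h(q^{-1/20})$.
\end{proof}

\begin{thebibliography}{BELP2}

\bibitem[AB]{AB} L.-P. Arguin and E. Bailey, \emph{Lower bounds for the large deviations of Selberg's central limit theorem}, Mathematika \textbf{71} (2025).

\bibitem[ABR]{ABR} L.-P. Arguin, P. Bourgade and M. Radziwi\l\l, \emph{The Fyodorov--Hiary--Keating conjecture. I}, arXiv:2007.00988.

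\bibitem[AC]{AC} L.-P. Arguin and N. Creighton, \emph{Upper bounds on large deviations of Dirichlet $L$-functions in the $q$-aspect}, J. Number Theory (2025).

\bibitem[BV]{BV} F. Berta and S. zur Verth, \emph{Non-vanishing of central values of $L$-functions with angular restrictions}, arXiv:2601.21642.

\bibitem[B]{B} S. Bettin, \emph{On the reciprocity law for the twisted second moment of Dirichlet $L$-functions}, Trans. Amer. Math. Soc. \textbf{368} (2016), 6887--6914.

\bibitem[BELP1]{BELP1} H. M. Bui, N. Evans, S. Lester and K. Pratt, \emph{Weighted central limit theorems for central values of $L$-functions}, arXiv:2109.06829.

\bibitem[BELP2]{BELP2} H. M. Bui, N. Evans, S. Lester and K. Pratt, \emph{The signs of products of central $L$-values of twists of modular forms}, preprint, 2026.

\bibitem[DWZZ]{DWZZ} Z. Dong, W. Wang, H. Zhang and S. Zhao, \emph{Small nonzero central values of Dirichlet $L$-functions}, arXiv:2612.27895.

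\bibitem[E]{E} A. Earnst, \emph{Non-vanishing of Dirichlet $L$-functions at the central point with restricted root number}, arXiv:2603.22124.

\bibitem[FKM]{FKM} \'E. Fouvry, E. Kowalski and Ph. Michel, \emph{Algebraic trace functions over the primes}, Duke Math. J. \textbf{163} (2014), 1683--1736.

\bibitem[GT]{GT} B. Green and T. Tao, \emph{Linear equations in primes}, Ann. of Math. \textbf{171} (2010), 1753--1850.

\bibitem[H]{H} B. Hough, \emph{The angle of large values of $L$-functions}, J. Number Theory \textbf{167} (2016), 353--393.

\bibitem[I]{I} A. E. Ingham, \emph{A note on Fourier transforms}, J. London Math. Soc. \textbf{9} (1934), 29--32.

\bibitem[IK]{IK} H. Iwaniec and E. Kowalski, \emph{Analytic number theory}, Amer. Math. Soc. Colloq. Publ. \textbf{53}, 2004.

\bibitem[KS]{KS} J. P. Keating and N. C. Snaith, \emph{Random matrix theory and $L$-functions at $s=1/2$}, Comm. Math. Phys. \textbf{214} (2000), 91--110.

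\bibitem[KN]{KN} E. Kowalski and A. Nikeghbali, \emph{Mod-Gaussian convergence and the value distribution of $\zeta(\frac12+it)$ and related quantities}, J. London Math. Soc. \textbf{86} (2012), 291--319.

\bibitem[RS]{RS} M. Radziwi\l\l\ and K. Soundararajan, \emph{Conditional lower bounds on the distribution of central values in families of $L$-functions}, Acta Arith. \textbf{214} (2024), 481--497.

\bibitem[Se]{Se} A. Selberg, \emph{Note on a paper by L. G. Sathe}, J. Indian Math. Soc. \textbf{18} (1954), 83--87.

\bibitem[So]{So} K. Sono, \emph{The second moment of quadratic Dirichlet $L$-functions}, J. Number Theory \textbf{206} (2020), 194--230.

\bibitem[S1]{S1} K. Soundararajan, \emph{Nonvanishing of quadratic Dirichlet $L$-functions at $s=\frac12$}, Ann. of Math. \textbf{152} (2000), 447--488.

\bibitem[S2]{S2} K. Soundararajan, \emph{Extreme values of zeta and $L$-functions}, Math. Ann. \textbf{342} (2008), 467--486.

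\bibitem[S3]{S3} K. Soundararajan, \emph{The distribution of values of zeta and $L$-functions}, arXiv:2112.03389.

\bibitem[Y]{Y} M. P. Young, \emph{The first moment of quadratic Dirichlet $L$-functions}, Acta Arith. \textbf{138} (2009), 73--99.

\end{thebibliography}

\end{document}
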